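\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{\indent\sc Theorem}[section]
\newtheorem{lem}[thm]{\indent\sc Lemma}
\newtheorem{cor}[thm]{\indent\sc Corollary}
\newtheorem{prop}[thm]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\indent\sc Definition}
\newtheorem{rem}[thm]{\indent\sc Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Gr}{\mathrm{Gr}}

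\title[The optimal determinant twist]{The optimal determinant twist for singular Hermitian metrics on ample vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32L05, Secondary 14J60, 32U25}
\keywords{Singular Hermitian metric, ample vector bundle, Griffiths positivity, symmetric power, Lelong number}

\begin{document}

\begin{abstract}
We determine the smallest twist that makes the symmetric powers of every ample vector bundle positively curved. For each rank $r\ge2$, each $k\ge1$ and each $t<1$, there is an ample vector bundle $E$ of rank $r$ such that $\Sym^k(E)\otimes(\det E)^t$ has no Griffiths semipositive metric, smooth or singular. Hence the theorem of Berndtsson and Mourougane--Takayama is sharp, and so is the twist in Iwai's characterization of nef, pseudo-effective and weakly positive bundles. We also find the optimal twist for exterior powers and, more generally, for rectangular Schur powers.
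\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a smooth projective variety, the positivity of a line bundle can be read off from its metrics. This is due to Kodaira \cite{Kod} for ampleness, and to Demailly \cite{Dem92} for nefness, bigness and pseudo-effectivity. In higher rank, Griffiths \cite{Gri} asked whether ample bundles carry Griffiths positive metrics. Liu, Sun and Yang \cite{LSY} obtained such a metric on a sufficiently high symmetric power, and Iwai treated the weaker notions of positivity.

\begin{thm}\cite[Theorem 1.2]{Iwa}\label{iwai}
For a vector bundle $E$ on a smooth projective variety, the following hold.
\begin{enumerate}
\item Nefness of $E$ is equivalent to the existence of an ample line bundle $A$ for which all the bundles $\Sym^k(E)\otimes A$, $k\ge1$, carry smooth Griffiths semipositive metrics.
\item Bigness in the sense of Viehweg is equivalent to the existence of a Griffiths semipositive singular metric on some $\Sym^k(E)\otimes A^{-1}$ with $A$ ample.
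\item Pseudo-effectivity is characterized as in $(1)$, with singular metrics.
\item Weak positivity is characterized as in $(3)$, with a bound for the Lelong numbers on a Zariski open set independent of $k$.
\end{enumerate}
\end{thm}

In (1), (3) and (4) one may use any ample $A$ such that $A\otimes(\det E)^{-1}$ is ample. For (3) and (4) this is the choice made in \cite[Section 4]{Iwa}, and for (1) it follows from Theorem \ref{berndtsson} below. The same factor $\det E$ appears in the theorem of Berndtsson \cite{Ber} and Mourougane--Takayama \cite{MT}: for ample $E$, the bundle $\Sym^k(E)\otimes\det E$ is Griffiths positive, and even Nakano positive (see also \cite{LSY}).

Griffiths' conjecture predicted that this factor is superfluous. The conjecture holds on curves \cite{Ume}, but it was recently disproved. Du and Xie \cite{DX} found an ample bundle of rank two on an abelian surface with no smooth Griffiths semipositive metric. A preprint of OpenAI \cite{OAI} gives counterexamples on $\PP^1\times\PP^1$, and Liu and Wan \cite{LW} give examples on all Hirzebruch surfaces which also exclude semipositive Finsler metrics. These theorems concern $E$ itself. They leave open how much of $\det E$ is needed, and whether a fixed symmetric power can take its place.

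Our main theorem answers both questions. Real powers of $\det E$ are explained in Section 2.

\begin{thm}\label{main}
Fix integers $r\ge2$, $k\ge1$ and a real number $t$. The following are equivalent.
\begin{enumerate}
\item[(A)] $t\ge1$.
\item[(B)] For every ample vector bundle $E$ of rank $r$ on a smooth projective variety, $\Sym^k(E)\otimes(\det E)^t$ has a Nakano positive smooth Hermitian metric.
\item[(C)] For every such $E$, $\Sym^k(E)\otimes(\det E)^t$ has a Griffiths semipositive singular Hermitian metric.
\end{enumerate}
Moreover, given $t<1$ and $k_0$, a single $E$ violates {\rm(C)} for all $k\le k_0$.
\end{thm}

The new implication is (C) $\Rightarrow$ (A). Since an ample bundle has all four properties in Theorem \ref{iwai}, it gives the limits of that theorem.

\begin{cor}\label{sharp}
Let $r\ge2$, $k_0\ge1$ and $t<1$.
\begin{enumerate}
\item There are an ample bundle $E$ of rank $r$ and an ample line bundle $A$, with $A\otimes(\det E)^{-t}$ ample, such that no $\Sym^k(E)\otimes A$ with $k\le k_0$ has a Griffiths semipositive singular metric. Thus the condition on $A$ stated after Theorem \ref{iwai} has the optimal exponent.
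\item The symmetric power needed in Theorem \ref{iwai}\,$(2)$, or in the theorem of Liu, Sun and Yang, is not bounded in terms of the rank.
\item Let $\tau_G(E)$ be Demailly's Griffiths threshold \cite{Dem22}, the infimum of those $s$ for which $h\otimes(\det h)^s$ is Griffiths positive for some smooth metric $h$ on $E$. The supremum of $\tau_G$ over ample bundles of rank $r$ is $1$.
\end{enumerate}
\end{cor}

Let $\Gamma^{k,p}$ be the Schur functor of the partition $(k,\dots,k)$ with $p$ parts, so that $\Gamma^{k,1}=\Sym^k$ and $\Gamma^{1,p}=\bigwedge^p$. Theorem \ref{main} is the case $p=1$ of the following.

\begin{thm}\label{schur}
Let $r\ge2$.
\begin{enumerate}
\item If $E$ is ample of rank $r$, then $\Gamma^{k,p}(E)\otimes(\det E)^t$ is Nakano positive for all $k\ge1$, $1\le p<r$ and $t\ge p$.
\item For every $k_0\ge1$ and $\varepsilon>0$ there is an ample bundle $E$ of rank $r$ on a smooth projective variety with the following property. Whenever $1\le k\le k_0$, $1\le p<r$ and $t\le p-\varepsilon$, the bundle $\Gamma^{k,p}(E)\otimes(\det E)^t$ has no Griffiths semipositive singular Hermitian metric.
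\end{enumerate}
\end{thm}

Part (1) is a standard consequence of \cite{Ber}. For part (2), we blow up many points of a projective bundle over a Grassmannian. The blow-ups force every semipositive metric to have a large Monge--Amp\`ere density (Section 3). When the Grassmannian is large, this determines the first derivative of the metric at one point, and the derivative is a positive linear map between matrix algebras (Section 4). Such a map exists only if $t$ is nearly $p$ or larger (Section 5). The varieties obtained have large dimension, so our results do not contain the surface examples above.

Several ingredients are borrowed. The combination of a closed analytic condition with the Zariski openness of ampleness is also the strategy of \cite{DX}. Lemma \ref{torus} is a form of the asymptotic estimate for multipoint Seshadri constants (cf.\ \cite{Kuc}). Lemma \ref{cloning} is a version of the bound on approximate cloning in quantum information theory (cf.\ \cite{Gis,KW}). It is related in spirit to Lempert's result, described in \cite[Section 1]{DX}, that Griffiths' problem has no fibrewise functorial solution.

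\section{Definitions and related results}

All varieties are complex and connected. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and normalize Lelong numbers by $\nu(\log|z|^2,0)=1$. The constant $-\infty$ counts as plurisubharmonic (psh). The projective bundle $\PP(F)$ parametrizes lines in $F^*$.

A \emph{twisted bundle} $F\langle\theta\rangle$ consists of a vector bundle $F$ and a smooth closed real $(1,1)$-form $\theta$. A metric $h$ on $F$ is said to have a positivity property on $F\langle\theta\rangle$ if $he^{-\varphi}$ has it for all local potentials $\varphi$ of $\theta$. On a projective manifold, the existence of such a metric depends only on the class of $\theta$. We write $F\otimes(\det E)^t$ for $F\langle\theta\rangle$ with $\theta\in tc_1(E)$.

A singular Hermitian metric is \emph{Griffiths semipositive} if the logarithm of the dual norm of every local holomorphic section of $F^*$ is psh \cite[Section 2.2]{PT}. In order to take limits, we allow the dual norm to degenerate.

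\begin{dfn}
A \emph{psh form} on $F\langle\theta\rangle$ is a family $H$ of semipositive Hermitian forms on the fibres of $F^*$ such that
\[
u=\log H(w)+\varphi
\]
is psh for each local holomorphic section $w$ of $F^*$ and each local potential $\varphi$ of $\theta$. Here $H(w)=H(w,w)$. We call these functions $u$ the \emph{weights} of $H$.
\end{dfn}

The dual of a Griffiths semipositive singular metric is a nonzero psh form. A nonzero psh form has positive trace almost everywhere, and it remains psh if a semipositive form is added to $\theta$. Sums of psh forms are psh forms, and so are integrals of locally bounded measurable families.

\begin{lem}\label{basic}
Let $F\langle\theta\rangle$ be a twisted bundle on a smooth projective variety $X$.
\begin{enumerate}
\item A bounded psh form defined outside a proper analytic subset extends to $X$.
\item Let $q\colon X'\to X$ be finite and surjective, with $X'$ smooth. If the pull-back of $F\langle\theta\rangle$ has a nonzero psh form, then so does $F\langle\theta\rangle$.
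\item Any sequence of nonzero psh forms has a subsequence which, after multiplication by positive constants, converges in $L^1$ to a nonzero psh form $H$. The weights converge in $L^1_{\rm loc}$ to the corresponding weight of $H$, unless the latter is $-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $H'$ is a bounded measurable family of semipositive forms, and that each $\log H'(w)+\varphi$ agrees almost everywhere with a psh function. In a local frame, the means of $e^\varphi H'$ over shrinking balls converge at every point, by polarization. The limits define a psh form equal to $H'$ almost everywhere. Together with the extension theorem for psh functions, this gives (1). For (2), sum over the sheets outside the branch locus and apply (1).

For (3), normalize the supremum of the trace, taken with respect to a smooth metric, to be $1$. Compactness for psh functions and polarization give a subsequence converging in $L^1$. Its weights converge in $L^1_{\rm loc}$ or tend to $-\infty$, so the limit is a psh form by the first paragraph. If the limit were zero, the mean value inequality would make the convergence uniform, against the normalization.
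\end{proof}

We use Gaveau's linear formulation \cite{Gav} of a Monge--Amp\`ere inequality.

\begin{dfn}
Let $\mu\ge0$ be a continuous $(n,n)$-form on an $n$-dimensional manifold, and let $u$ be psh. We write $\MA(u)\ge\mu$ if $u\equiv-\infty$ or
\[
dd^cu\wedge\omega^{n-1}\ge(\mu/\omega^n)^{1/n}\,\omega^n
\]
for every continuous positive $(1,1)$-form $\omega$. For a psh form, $\MA(H)\ge\mu$ means that all its weights satisfy this.
\end{dfn}

\begin{rem}\label{MArem}
Since $dd^cu\ge0$, it suffices to test forms $\omega$ with constant coefficients in charts, and a closed set of measure zero may be ignored. If $u$ is smooth, the condition says that $(dd^cu)^n\ge\mu$, by the arithmetic--geometric mean inequality.

The condition is preserved when psh forms are integrated. Indeed, for a constant form $\omega=dd^c\xi$ it says that $u-c\xi$ is $\omega$-subharmonic on every open set where the constant $c$ is at most $(\mu/\omega^n)^{1/n}$. The logarithm of an integral of exponentials of subharmonic functions is subharmonic.
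\end{rem}

We also use two published results.

\begin{thm}\cite[Theorem 1.2]{Ber}\label{berndtsson}
Let $\pi\colon \mathcal X\to X$ be a holomorphic submersion between smooth projective varieties, and let $L$ be an ample line bundle on $\mathcal X$. Then $\pi_*(K_{\mathcal X/X}\otimes L)$ has a Nakano positive smooth metric.
\end{thm}

\begin{thm}[Bloch--Gieseker, {\cite[Theorem 4.1.10]{Laz}}]\label{BG}
The class of a $\mathbb Q$-line bundle on a smooth projective variety becomes the class of a line bundle on some smooth finite cover.
\end{thm}

\section{A volume estimate obtained by blowing up points}

Let $n\ge2$, $\Lambda=\mathbb Z[\sqrt{-1}]^n$ and $\T=\C^n/\Lambda$, and let $dV$ be Lebesgue measure. For a positive $(1,1)$-form $\omega$ on $\C^n$, put $|\omega|=(\omega^n/dV)^{1/n}$.

Let $Z\subset\T$ consist of $m^n$ points, and let $b$ be the blow-up of $Z$, with total exceptional divisor $D$. We say that $Z$ is \emph{adapted} to a constant positive form $\omega$ if the class $b^*[\omega]-\frac1m[D]$ is K\"ahler. We denote by $\widetilde Z$ the preimage of $Z$ in $\C^n$.

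\begin{lem}\label{torus}
Given finitely many constant positive forms $\omega_j$ with $|\omega_j|>1$, some set $Z$ is adapted to all of them.
\end{lem}

\begin{proof}
Classes of $\mathbb Q$-line bundles are dense among the constant real $(1,1)$-forms on $\T$. Choose rational forms $0<\omega_j''<\omega_j'<\omega_j$ with $|\omega_j''|\ge1$, and choose $m$ such that each $m\omega_j''$ represents a very ample line bundle $L_j$.

Fix $j$. Then $n$ general members of $|L_j|$ meet transversally in $L_j^n\ge m^n$ points. A curve $C$ is not contained in all of these members, so $L_j\cdot C$ is at least the sum of the multiplicities of $C$ at these points. If we blow up $m^n$ of them, the class $b^*[\omega_j'']-\frac1m[D]$ is therefore nef. It is also $b$-ample, so $b^*[\omega_j']-\frac1m[D]$ is ample.

Ampleness is a Zariski open condition on the irreducible variety of configurations of $m^n$ distinct points. Hence a general configuration works for every $j$.
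\end{proof}

The next two lemmas concern poles placed on the fine periodic set $\rho\widetilde Z$. The first constructs them, and the second estimates the curvature which they require.

\begin{lem}\label{pack}
Let $\Theta$ be a continuous positive $(1,1)$-form on $\C^n$, and let $f$ be a smooth function with compact support such that $0\le f<|\Theta|$. There are finitely many constant positive forms $\omega_j$, with $|\omega_j|>1$, having the following property. If $Z$ is adapted to them and $\rho>0$ is small, then there is a compactly supported function $\psi_\rho$, smooth outside $\rho\widetilde Z$, such that $\Theta+dd^c\psi_\rho\ge0$ and
\[
\psi_\rho(z)-\frac{\rho^2f(y)}{m}\log|z-y|^2\quad\text{is smooth near each }y\in\rho\widetilde Z .
\]
\end{lem}

\begin{proof}
For $x\in\supp f$, a suitable multiple $\omega$ of $\Theta(x)$ satisfies $|\omega|>1$ and $f\omega<\Theta$ near $x$. Thus we can choose finitely many forms $\omega_j$ with $|\omega_j|>1$, and test functions $\chi_j\ge0$, such that $f\omega_j<\Theta$ on $\supp\chi_j$ and $\sum\chi_j=1$ near $\supp f$. Let $Z$ be adapted to the $\omega_j$.

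The class $b^*[\omega_j]-s[D]$ is K\"ahler for some $s>1/m$. Hence there is an $\omega_j$-psh function on $\T$ which is smooth outside $Z$ and equals $s\log|z-a|^2+O(1)$ near each $a\in Z$. On a small ball around $a$, replace it by its regularized maximum with $\frac1m\log|z-a|^2-C$, where $C$ is large. We obtain $\omega_j$-psh functions $\psi_j$, smooth outside $Z$, which equal $\frac1m\log|z-a|^2$ plus a constant on disjoint balls $B(a,r_1)$, with $r_1$ independent of $j$.

Let $\ell$ be a smooth psh function equal to $\log|z|^2$ for $|z|\ge r_1/2$. Put
\[
\sigma(z)=\tfrac1m\bigl(\log|z|^2-\ell(z)\bigr),\qquad
\tau_j(z)=\psi_j(z)-\sum_{a\in\widetilde Z}\sigma(z-a).
\]
Each $\tau_j$ is smooth, periodic and $\omega_j$-psh. Define
\[
\psi_\rho(z)=\rho^2f(z)\sum_j\chi_j(z)\,\tau_j(z/\rho)+\rho^2\sum_{a\in\widetilde Z}f(\rho a)\,\sigma(z/\rho-a).
\]
This function has the required poles. In the following formulas, the coefficients of $dd^c\tau_j$ and $dd^c\psi_j$ are evaluated at $z/\rho$. On a ball $B(\rho a,\rho r_1)$ with $f(\rho a)>0$, we have $f=f(\rho a)+O(\rho)$ and $\sum\chi_j=1$, so
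\[
dd^c\psi_\rho=f(\rho a)\sum_j\chi_j\,dd^c\psi_j+O(\rho).
\]
Elsewhere $dd^c\psi_\rho=f\sum_j\chi_j\,dd^c\tau_j+O(\rho)$. In both cases
\[
dd^c\psi_\rho\ge-f\sum_j\chi_j\omega_j-O(\rho).
\]
The form $\Theta-f\sum\chi_j\omega_j$ is positive on a compact neighborhood of $\supp f$, and this neighborhood contains $\supp\psi_\rho$ for small $\rho$. The lemma follows.
\end{proof}

\begin{lem}\label{force}
Let $Z$ be adapted to $\omega$, and let $f\ge0$ be continuous on an open set $U\subset\C^n$. Suppose that psh functions $u_\rho$ converge in $L^1_{\rm loc}(U)$ to a psh function $u$ along a sequence $\rho\to0$, and that
\[
\nu(u_\rho,y)\ge(1-\rho)\,\frac{\rho^2f(y)}m\qquad(y\in U\cap\rho\widetilde Z).
\]
Then $dd^cu\wedge\omega^{n-1}\ge f\,dV$ on $U$.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a test function on $U$, and put $c=\int\chi f\,dV$. On any bounded subset of $\C^n$, the closed positive currents
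\[
T_\rho=\rho^{2n-2}\sum_{\gamma\in\Lambda}\chi(\rho\gamma)\,dd^c\bigl[u_\rho(\rho(z+\gamma))\bigr]
\]
are defined for small $\rho$. Convergence of Riemann sums gives $\liminf\nu(T_\rho,a)\ge c/m$ for $a\in\widetilde Z$.

Let $g$ be a test function on $\C^n$, let $g^{\rm per}=\sum_\gamma g(\cdot-\gamma)$, and let $\kappa$ be a constant $(n-1,n-1)$-form. The masses of $dd^cu_\rho$ are locally bounded, so a change of variables yields
\begin{align*}
\int T_\rho\wedge g\kappa&=\int\sum_\gamma\chi(\rho\gamma)\,g(y/\rho-\gamma)\,dd^cu_\rho(y)\wedge\kappa\\
&=\int\chi(y)\,g^{\rm per}(y/\rho)\,dd^cu_\rho(y)\wedge\kappa+O(\rho).
\end{align*}
Consequently a subsequence of $T_\rho$ converges to a periodic closed positive current $T$, which we regard as a current on $\T$. Choosing $g$ with $g^{\rm per}=1$, we get
\[
\int_\T T\wedge\omega^{n-1}=\int\chi\,dd^cu\wedge\omega^{n-1}.
\]
By upper semicontinuity, $T$ has Lelong number at least $c/m$ at each point of $Z$. Thus $b^*T-\frac cm[D]$ is a positive current. Since $(-D)^n=-m^n$,
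\[
0\le\Bigl(b^*[T]-\frac cm[D]\Bigr)\cdot\Bigl(b^*[\omega]-\frac1m[D]\Bigr)^{n-1}=\int_\T T\wedge\omega^{n-1}-c .
\]
This is the assertion.
\end{proof}

Fix $r\ge2$ and a finite set $\mathcal S$ of triples $(k,p,t)$ with $k\ge1$, $1\le p<r$ and $t\ge0$. For such a triple we always write
\[
\lambda=pk+rt>0 .
\]
We study the consequences of the following hypothesis.
\begin{enumerate}
\item[$(*)$] For every ample bundle $E$ of rank $r$ on a smooth projective variety, there is $(k,p,t)\in\mathcal S$ such that $\Gamma^{k,p}(E)\otimes(\det E)^t$ has a nonzero psh form.
\end{enumerate}

\begin{prop}\label{volume}
Let $Y$ be a smooth projective variety containing $\C^n$ as a Zariski open set. Let $G$ be a vector bundle of rank $r$ on $Y$, with projection $\pi\colon\PP(G)\to Y$. Let $\theta_G\in c_1(G)$ be a smooth form, and let $\theta$ be a smooth form representing a $\mathbb Q$-line bundle. Suppose that a K\"ahler form $\Omega\in c_1(\OO_{\PP(G)}(1))+\pi^*[\theta]$ and a continuous positive $(1,1)$-form $\Theta$ on $Y$ satisfy $\Omega>\pi^*\Theta$.

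If $(*)$ holds, then for some $(k,p,t)\in\mathcal S$ there is a nonzero psh form $H$ on $\Gamma^{k,p}(G)\langle t\theta_G+\lambda\theta\rangle$ with
\[
\MA(H)\ge\lambda^n\Theta^n .
\]
\end{prop}

\begin{proof}
Step 1. We construct ample bundles. Fix a smooth function $f$ with compact support in $\C^n$ and $0\le f<|\Theta|$. Fix also a finite set $\mathcal F$ of constant positive forms $\omega$ with $|\omega|>1$. By Lemma \ref{torus}, choose $Z$ adapted to $\mathcal F$ and to the forms of Lemma \ref{pack}. For small $\rho$, let $X_\rho$ be the blow-up of $Y$ at the points $y\in\rho\widetilde Z$ where $f(y)>0$. Denote the exceptional divisors by $D_y$, and put $\epsilon_y=\rho^2f(y)/m$. We omit pull-backs from the notation.

On $\PP(G)\times_YX_\rho$, the form $\Omega+dd^c\psi_\rho-\sum\epsilon_y[D_y]$ is smooth and semipositive. Hence $[\Omega]-\sum\epsilon_y[D_y]$ is nef. On the other hand, $[\Omega]-\sum\epsilon_y'[D_y]$ is K\"ahler for all small $\epsilon'_y>0$. Taking a convex combination, we find rational numbers $s_y\ge(1-\rho)\epsilon_y$ such that $[\Omega]-\sum s_y[D_y]$ is ample.

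By Theorem \ref{BG}, some smooth finite cover of $X_\rho$ carries a line bundle $L$ of class $[\theta]-\sum s_y[D_y]$. The bundle $E=G\otimes L$ on this cover is ample.

Step 2. We descend to $Y$. As twisted bundles,
\[
\Gamma^{k,p}(E)\otimes(\det E)^t=\Gamma^{k,p}(G)\Bigl\langle t\theta_G+\lambda\theta-\lambda\sum s_y[D_y]\Bigr\rangle ,
\]
where $[D_y]$ is represented by the curvature of a smooth metric on $\OO(D_y)$. By $(*)$ and Lemma \ref{basic}(2), the right-hand side has a nonzero psh form on $X_\rho$ for some triple in $\mathcal S$. Multiply this form by $\prod|\sigma_y|^{2\lambda s_y}$, where $\sigma_y$ is the canonical section of $\OO(D_y)$, and apply Lemma \ref{basic}(1). We obtain a nonzero psh form $H_\rho$ on $\Gamma^{k,p}(G)\langle t\theta_G+\lambda\theta\rangle$ over $Y$. All its weights have Lelong number at least $\lambda s_y$ at $y$.

Step 3. We pass to the limit. Choose a sequence $\rho\to0$ along which the triple is constant. Lemmas \ref{basic}(3) and \ref{force} give a nonzero psh form whose weights $u\not\equiv-\infty$ satisfy
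\begin{equation}\label{finite}
dd^cu\wedge\omega^{n-1}\ge\lambda f\,dV\qquad(\omega\in\mathcal F)
\end{equation}
on $\C^n$.

Let $\omega^{(1)},\omega^{(2)},\dots$ be dense among the constant positive forms with $|\omega|=1$. Choose functions $f_i$ as in Step 1 converging locally uniformly to $|\Theta|$, and apply \eqref{finite} with $f=f_i$ and $\mathcal F=\{(1+1/i)\omega^{(j)}:j\le i\}$. Pass again to a subsequence with a constant triple, and use Lemma \ref{basic}(3). The weights $u\not\equiv-\infty$ of the limit $H$ satisfy
\[
dd^cu\wedge\omega^{n-1}\ge\lambda|\Theta|\,dV
\]
on $\C^n$ for all constant $\omega$ with $|\omega|=1$. By Remark \ref{MArem}, $\MA(H)\ge\lambda^n\Theta^n$ on $Y$.
\end{proof}

\section{A projective bundle over a Grassmannian}

Fix $d\ge1$. Put $V=\C^r$ and $W=\Sym^dV$, with their standard Hermitian structures. For a triple in $\mathcal S$, put $\Gamma=\Gamma^{k,p}(V)$, with a $U(V)$-invariant Hermitian structure. We denote the actions of $g\in GL(V)$ by $g_W$ and $g_\Gamma$. For $B\in\Herm(V)$, we denote the infinitesimal actions by $\dot B_W$ and $\dot B_\Gamma$. In particular $\dot I_W=d\,\Id$ and $\dot I_\Gamma=pk\,\Id$.

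\subsection{The K\"ahler form}
For $N>r$, let $\Gr$ be the Grassmannian of $r$-dimensional subspaces of $\C^N$, with tautological subbundle $S$. Let $Y_N\to\Gr$ be the bundle of lines in $\Hom(\Sym^dS,W)$, and let $G$ be the pull-back of $S^*$. The dimension of $Y_N$ is $n=n_1+n_2$, where
\[
n_1=r(N-r),\qquad n_2=(\dim W)^2-1 .
\]
A point of $Y_N$ is represented by an injective map $M\colon V\to\C^N$ and a nonzero $P\in\End W$, modulo
\begin{equation}\label{equiv}
(M,P)\sim(Mg,\,cPg_W)\qquad(g\in GL(V),\ c\in\C^*).
\end{equation}
The fibre of $G^*$ at this point is $M(V)$. The pairs
\begin{equation}\label{chart}
M=\begin{pmatrix}I\\ z\end{pmatrix},\qquad\tr P=\dim W,
\end{equation}
where $z$ is an $(N-r)\times r$ matrix, form a Zariski open set isomorphic to $\C^n$. Let $y_0$ be the point $z=0$, $P=\Id$, and let $M_0$ be the corresponding matrix.

Put $h=M^*M$, $\|P\|_h^2=\tr(Ph_W^{-1}P^*)$ and
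\[
\varphi=\frac1d\log\|P\|_h^2+2\log\det h,\qquad\theta=dd^c\varphi,\qquad\theta_G=dd^c\log\det h .
\]
Under \eqref{equiv}, $\varphi$ changes by $\frac1d\log|c|^2+2\log|\det g|^2$. Hence $\theta$ is a form on $Y_N$ representing a $\mathbb Q$-line bundle. The form $\theta_G\in c_1(G)$ is the pull-back of the Pl\"ucker form of $\Gr$.

By the Cauchy--Binet formula, $(\det h)h^{-1}=JJ^*$ for a matrix $J$ of signed $(r-1)$-minors of $M$. Therefore $(\det h)^d\|P\|_h^2$ is a sum of squared absolute values of polynomials in $(M,P)$, and so $\theta\ge\theta_G$. On the fibres of $Y_N\to\Gr$, the form $\theta$ is $1/d$ times the Fubini--Study form. Since $\theta-\theta_G\ge0$ is positive on these fibres, $\theta$ is K\"ahler.

Define a continuous function $\varrho\colon Y_N\to[0,1]$ by
\[
\varrho=\dim W\cdot\min_{x\in W\setminus0}\frac{|Px|^2}{\|P\|_h^2\,\langle h_Wx,x\rangle}.
\]
It is invariant under $U(N)$, and $\varrho(y_0)=1$.

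\begin{lem}\label{kahler}
For $0<\eta<1$, there are $\Omega$ and $\Theta$ as in Proposition \ref{volume} such that
\[
\Theta=2(1-\eta)\,\theta_G+\frac\eta2\,\theta\qquad\text{on }\{\varrho\ge1/2\}.
\]
\end{lem}

\begin{proof}
For $v\in V\setminus0$, consider the psh functions
\[
\Phi_0=\frac1d\log|P(v^d)|^2+2\log\det h,\qquad\Phi_1=\log|Mv|^2+\varphi .
\]
Both are potentials for the class $c_1(\OO_{\PP(G)}(1))+\pi^*[\theta]$, and $\Phi_0-\Phi_1$ is a function on $\PP(G)$. The form $\Omega_1=dd^c\Phi_1$ is K\"ahler and satisfies $\Omega_1\ge\pi^*\theta$, while $dd^c\Phi_0\ge2\pi^*\theta_G$.

We have $\Phi_0-\Phi_1\ge\frac1d\log(\varrho/\dim W)$. So for large $C$, a regularized maximum $\Phi$ of $\Phi_0$ and $\Phi_1-C$ is a smooth psh potential for the same class, equal to $\Phi_0$ over $\{\varrho>1/3\}$. Choose a continuous $\kappa\colon Y_N\to[0,1]$, supported in $\{\varrho>1/3\}$ and equal to $1$ on $\{\varrho\ge1/2\}$. Then
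\[
\Omega=(1-\eta)\,dd^c\Phi+\eta\,\Omega_1,\qquad\Theta=2(1-\eta)\kappa\,\theta_G+\frac\eta2\,\theta
\]
satisfy $\Omega-\pi^*\Theta\ge\frac\eta2\Omega_1>0$.
\end{proof}

\subsection{The derivative of a psh form}
A linear map between spaces of Hermitian endomorphisms is called \emph{positive} if it preserves semipositivity.

\begin{prop}\label{derivative}
Assume $(*)$. Then for some $(k,p,t)\in\mathcal S$ there is a positive linear map $\LL\colon\Herm(W)\to\Herm(\Gamma)$ such that
\begin{equation}\label{intertwine}
\LL(\dot B_W)=\dot B_\Gamma+t(\tr B)\,\Id\qquad(B\in\Herm(V)).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{volume} to $Y_N$, using Lemma \ref{kahler} with $\eta=1/N$. We restrict to an infinite set of $N$ for which the resulting triple $(k,p,t)$ is the same. Below, $C$ denotes positive constants independent of $N$.

Step 1. We make the form invariant and smooth. Let $H$ be the psh form obtained on $Y_N$. For $w\in\Gamma$, put
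\[
\HH_0(M,P;w)=H\bigl(\Gamma^{k,p}(M)w\bigr)\,(\det h)^t\,e^{\lambda\varphi}.
\]
The weights of $H$ arise by substituting local holomorphic maps $M,P,w$ into $\log\HH_0$. Moreover
\begin{equation}\label{homog}
\HH_0(Mg,cPg_W;w)=|c|^{2\lambda/d}\,|\det g|^{2(t+2\lambda)}\,\HH_0(M,P;g_\Gamma w).
\end{equation}

Fix a smooth compactly supported function $\chi\ge0$ on $GL(W)$, independent of $N$, which is $U(W)$-bi-invariant and positive on $U(W)$. Using Haar measures, define
\[
\HH(M,P;w)=\int_{GL(W)}\int_{U(N)}\HH_0(UM,\gamma P;w)\,\chi(\gamma)\,dU\,d\gamma .
\]
This function again satisfies \eqref{homog} and corresponds to a psh form.

The action $P\mapsto\gamma P$ preserves $\theta_G$. It multiplies $\theta_G^{n_1}\wedge\theta^{n_2}$ by its Jacobian on the projective space of $\End W$, which does not depend on $N$. We take $\supp\chi$ so close to $U(W)$ that this Jacobian is at least $1/2$, and that each $\gamma\in\supp\chi$ maps $\{\varrho>3/4\}$ into $\{\varrho\ge1/2\}$. By Lemma \ref{kahler} and Remark \ref{MArem}, the weights $u$ of $\HH$ satisfy
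\begin{equation}\label{lower}
\MA(u)\ge\frac{\lambda^n}2\binom n{n_1}\bigl(2(1-\eta)\bigr)^{n_1}\Bigl(\frac\eta2\Bigr)^{n_2}\theta_G^{n_1}\wedge\theta^{n_2}\qquad\text{near }y_0 .
\end{equation}

By unitary invariance, we may write $\HH(M,P;w)=\Psi(M^*M,P^*P;w)$. For invertible $P$,
\begin{equation}\label{conv}
\Psi(I,P^*P;w)=\int F(\gamma;w)\,\chi(\gamma P^{-1})\,d\gamma,
\end{equation}
where $F(\gamma;w)=\int\HH_0(UM_0,\gamma;w)\,dU$. Together with \eqref{homog}, this shows that $\Psi(h,Q;w)$ is smooth for $h>0$ and $Q>0$.

The form $\Psi(I,\Id;\cdot)$ is nonzero, because $(U,\gamma)\mapsto(UM_0,\gamma)\in Y_N$ is a submersion and $H$ has positive trace almost everywhere. It is $U(V)$-invariant by \eqref{homog}. Since $\Gamma$ is irreducible, we can normalize so that
\[
\Psi(I,\Id;w)=|w|^2 .
\]

Step 2. We control the dependence on $P$. The trace $\tr F(\gamma;\cdot)$ has psh logarithm on $\End W\setminus0$ and is homogeneous of degree $2\lambda/d$. Functions of this kind with supremum $1$ on the unit sphere form a compact subset of $L^1_{\rm loc}$, and none of them vanishes on an open set. Hence
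\[
\sup_{\supp\chi}\tr F\le C\int\chi\tr F\,d\gamma=C\dim\Gamma .
\]
By \eqref{conv}, for $|w|=1$ the derivatives of $P\mapsto\Psi(I,P^*P;w)$ of order at most two at $P=\Id$ are bounded by $C$. In particular, the linear maps $\LL_N\colon\Herm(W)\to\Herm(\Gamma)$ defined by
\[
\langle\LL_N(Q)w,w\rangle=\frac{d}{ds}\Big|_{s=0}\Psi(I,\Id+sQ;w)
\]
are uniformly bounded. By \eqref{homog}, $\LL_N(\Id)=\frac\lambda d\Id$.

These maps are positive. To see this, let $\Pi$ be an orthogonal projection of rank one in $W$, and put $P_\zeta=\Id+(\zeta-1)\Pi$. Then $P_\zeta\ne0$ for all $\zeta\in\C$, and
\[
\zeta\longmapsto\HH(M_0,P_\zeta;w)=\Psi\bigl(I,\Id+(|\zeta|^2-1)\Pi;w\bigr)
\]
is a radial subharmonic function on $\C$. It is therefore nondecreasing in $|\zeta|$, which gives $\LL_N(\Pi)\ge0$.

Step 3. We determine the dependence on $h$. Fix $w$ with $|w|=1$, and define $a_w\in\Herm(V)$ by
\[
\tr(a_wB)=\frac d{ds}\Big|_{s=0}\Psi(I+sB,\Id;w).
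\]
Differentiating \eqref{homog} along $g=e^{sB/2}$ gives
\begin{equation}\label{euler}
\tr(a_wB)+\langle\LL_N(\dot B_W)w,w\rangle=(t+2\lambda)\tr B+\langle\dot B_\Gamma w,w\rangle .
\end{equation}
For $B=I$ this reads $\tr a_w+\lambda=(t+2\lambda)r+pk$, so that
\begin{equation}\label{trace}
\tr a_w=2\lambda r .
\end{equation}

In the chart \eqref{chart}, consider the weight
\[
u(z,P)=\log\Psi(I+z^*z,P^*P;w),
\]
which is smooth near $y_0$. Its Levi form at $y_0$ has no terms mixing $z$ and $P$. The $z$-block is $\tr(a_wz^*z)$, so $a_w\ge0$. The $P$-block is bounded by $C$, by Step 2. The Levi form of $\log\det h$ at $y_0$ is $\tr(z^*z)$. Thus at $y_0$,
\[
(dd^cu)^n\le C\binom n{n_1}(\det a_w)^{N-r}\,\theta_G^{n_1}\wedge\theta^{n_2}.
\]
Compare this with \eqref{lower}. Since $n_1=r(N-r)$, while $n_2$ is independent of $N$, we get
\[
\det a_w\ge\bigl(2\lambda(1-1/N)\bigr)^r\,(CN^{n_2})^{-1/(N-r)} .
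\]
The right-hand side tends to $(2\lambda)^r$ as $N\to\infty$. By \eqref{trace} and the equality case of the arithmetic--geometric mean inequality, $a_w\to2\lambda I$.

Let $\LL$ be the limit of a subsequence of $\LL_N$. It is positive, and \eqref{euler} becomes \eqref{intertwine} in the limit.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{schur} and Corollary \ref{sharp}}

We keep the notation of Section 4.

\begin{lem}\label{cloning}
If a positive linear map $\LL\colon\Herm(W)\to\Herm(\Gamma)$ satisfies \eqref{intertwine}, then $t\ge p-\lambda/d$.
\end{lem}

\begin{proof}
Let $dv$ be the invariant probability measure on the unit sphere of $V$, and let $\Pi_v$ be the orthogonal projection of $W$ onto $\C v^d$. By Schur's lemma, $\dim W\int\Pi_v\,dv=\Id$. We claim that
\begin{equation}\label{moment}
\dim W\int\langle Bv,v\rangle\,\Pi_v\,dv=\frac{\dot B_W+(\tr B)\,\Id}{d+r}\qquad(B\in\Herm(V)).
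\end{equation}
Indeed, the orthogonal projection of $W\otimes V$ onto $\Sym^{d+1}V$ has the two expressions
\[
\dim\Sym^{d+1}V\int\Pi_v\otimes vv^*\,dv=\frac1{d+1}\Bigl(\Id+\sum_{i=1}^d(i,d+1)\Bigr),
\]
where $(i,d+1)$ exchanges two factors of $V^{\otimes(d+1)}$. Multiply by $\Id\otimes B$ and take the trace over the last factor. Since $\dim\Sym^{d+1}V=\frac{d+r}{d+1}\dim W$, we obtain \eqref{moment}.

Put $R(v)=\dim W\cdot\LL(\Pi_v)\ge0$. Taking $B=I$ in \eqref{intertwine} gives $\LL(\Id)=\frac\lambda d\Id$. Hence
\begin{equation}\label{povm}
\int R(v)\,dv=\frac\lambda d\,\Id,\qquad
\int\langle Bv,v\rangle R(v)\,dv=\frac{\dot B_\Gamma+(t+\lambda/d)(\tr B)\,\Id}{d+r}.
\end{equation}
Let $B$ run through an orthonormal basis of $\Herm(V)$ for the trace form. Then
\[
\sum_B\langle Bv,v\rangle B=vv^*,\qquad\sum_B(\tr B)B=I,
\]
and $\sum_B\dot B_\Gamma^2$ is the Casimir operator. It acts on $\Gamma$ by the scalar
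\[
\sum_{j=1}^pk(k+r+1-2j)=pk(k+r-p).
\]
The infinitesimal action of $vv^*$ on $\Gamma$ has eigenvalues at most $k$, because every entry of a weight of $\Gamma$ is at most $k$. Multiply the second identity in \eqref{povm} by $\dot B_\Gamma$, sum over $B$, and take the trace. Since $R(v)\ge0$, we find
\[
\frac{pk(k+r-p)+(t+\lambda/d)\,pk}{d+r}\le\frac{k\lambda}d .
\]
Using $\lambda=pk+rt$, this simplifies to $(r-p)(p-t)\le(r-p)\lambda/d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schur}]
(1) Let $\pi\colon\mathcal X\to X$ be the Grassmann bundle of rank $p$ quotients of $E$, with universal quotient $\mathcal Q$. The line bundle $\det\mathcal Q$ is ample, since $\bigwedge^pE$ is ample. From $K_{\mathcal X/X}=(\det\mathcal Q)^{-r}\otimes\pi^*(\det E)^p$ we get
\[
\pi_*\bigl(K_{\mathcal X/X}\otimes(\det\mathcal Q)^{k+r}\bigr)=\Gamma^{k,p}(E)\otimes(\det E)^p .
\]
Theorem \ref{berndtsson} gives the case $t=p$. Larger $t$ follow because $\det E$ is ample.

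(2) We may assume that $\varepsilon<1$. Let
\[
\mathcal S=\{(k,p,p-\varepsilon):1\le k\le k_0,\ 1\le p<r\},
\]
and choose $d>r(k_0+r)/\varepsilon$. Then $\lambda/d<\varepsilon$ for every triple in $\mathcal S$. If $(*)$ held, Proposition \ref{derivative} and Lemma \ref{cloning} would give $\varepsilon\le\lambda/d$ for one of them. So $(*)$ is false.

This means that for some ample $E$ of rank $r$, none of the bundles $\Gamma^{k,p}(E)\otimes(\det E)^{p-\varepsilon}$ has a nonzero psh form. As $\det E$ is ample, the same holds for all smaller exponents. In particular, none of these bundles has a Griffiths semipositive singular metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (B) $\Rightarrow$ (C) is immediate. The remaining assertions are the case $p=1$ of Theorem \ref{schur}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
(1) Choose a rational $t'$ with $\max(t,0)<t'<1$. The proof of Theorem \ref{schur} gives an ample $E$ such that $\Sym^k(E)\otimes(\det E)^{t'}$ has no nonzero psh form for $k\le k_0$. By Lemma \ref{basic}(2), this remains true on any smooth finite cover. By Theorem \ref{BG}, we may choose a cover carrying a line bundle $A$ with $c_1(A)=t'c_1(E)$. This $A$ has the required properties.

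(2) For $E$ as in (1) and $k\le k_0$, the bundle $\Sym^k(E)$ has no Griffiths semipositive singular metric. Neither does its twist by the inverse of any ample line bundle.

(3) Every smooth metric on $E\otimes\det E$ has the form $h\otimes\det h$. So $\tau_G(E)\le1$ for ample $E$, by Theorem \ref{schur}(1). Theorem \ref{main} gives ample bundles of rank $r$ with $\tau_G(E)\ge t$ for any $t<1$.
\end{proof}

\begin{rem}
The proof uses $(*)$ only for the bundles in Step 1 of Proposition \ref{volume}. Thus the examples are twists of $G$ on finite covers of blow-ups of $Y_N$ at finitely many points, and their dimension grows with $d$ and $N$. We have not determined the optimal exponent when the dimension of the base is fixed and at least two, nor for non-rectangular Schur powers.
\end{rem}

\end{document}
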